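\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Typical dynamics of circle coverings]{Typical dynamics of Double Standard Maps and multicritical circle coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a circle covering with negative Schwarzian derivative and any finite number of non-flat critical points. We prove that for all $a$ outside a set of Hausdorff dimension less than one, every critical point of $f+a$ is attracted to a cycle or satisfies the Collet--Eckmann condition. Outside such a set, either finitely many attracting cycles or a single absolutely continuous invariant measure describe almost every orbit. The proof uses neither complex extensions nor renormalization.
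\end{abstract}

\maketitle

\section{Introduction}

Parameter exclusion shows that chaotic one-dimensional maps occur with positive probability, but it says nothing about the excluded parameters. Here we describe all parameters outside a set of dimension less than one, for circle coverings with arbitrarily many critical points.

The model is the family of \emph{double standard maps} \cite{MR},
\[
f_{a,b}(x)=2x+a+\frac b\pi\sin2\pi x\pmod 1 .
\]
For $b<1$, a map without attracting or neutral cycles is expanding. At $b=1$ a cubic critical point appears. Maps with an attracting cycle are then dense \cite{LvS}, and strongly recurrent maps with their own universal geometry occur \cite{LS}. Benedicks, Misiurewicz and Rodrigues \cite{BMR} studied this transition near parameters with a preperiodic critical point, where the methods of \cite{Ja,BC} give many chaotic maps. The question remains what a typical critical map does. According to the conjecture of Palis \cite{Pa}, finitely many physical measures should describe almost all of its orbits.

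For the quadratic family this was proved by Lyubich \cite{Ly}, and Avila and Moreira \cite{AM} showed that almost every non-hyperbolic quadratic map is Collet--Eckmann. These results extend to other unimodal families \cite{ALM,ALS,Cl}. They rely on complex methods adapted to a single critical point. With several critical points the known results are partial. Tsujii \cite{Ts} and Gao and Shen \cite{GS} obtain Collet--Eckmann parameters near maps whose critical orbits are already assumed to expand. Smania \cite{Sm} shows that solenoidal attractors of bounded combinatorics occur with probability zero in generic analytic families. For critical circle homeomorphisms, the parameters with irrational rotation number have measure zero \cite{Sw}, and even dimension less than one \cite{GSw}, but there chaotic maps do not occur.

We work in the following class. Let $F\colon\R\to\R$ be an increasing $C^1$ map with $F(x+1)=F(x)+d$, where $d\ge2$ is an integer. Assume that its critical set $\Cr$ has $N$ points modulo $1$, where $1\le N<\infty$, and that
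\begin{itemize}
\item off $\Cr$ the map is $C^3$ and its Schwarzian derivative $SF$ is negative;
\item near each $c\in\Cr$ we have $|F(x)-F(c)|=|\phi_c(x)|^{\ell_c}$, with $\ell_c>1$ real and $\phi_c$ a local $C^3$ diffeomorphism.
\end{itemize}
Put $F_a=F+a$, and let $f_a$ be the induced map of $\R/\Z$. For example, $F'$ may be a constant multiple of $\prod_j|\sin\pi(x-c_j)|^{\ell_j-1}$. The choice $F'=4\cos^2\pi x$ gives $f_{a,1}$.

\begin{thma}
There is $s=s(F)<1$ with the following property. Let $x\in\R/\Z$. For all $a$ outside a set of Hausdorff dimension at most $s$, either $x$ is attracted to an attracting cycle of $f_a$, or
\[
\liminf_{n\to\infty}\frac1n\log (f_a^n)'(f_a(x))>0 .
\]
In particular, outside a set of dimension at most $s$, every critical point of $f_a$ is attracted to an attracting cycle or satisfies the Collet--Eckmann condition.
\end{thma}

This is our main result. To our knowledge it is the first dichotomy of this kind for analytic families with several interacting critical points. It has the following consequence for the statistics of orbits.

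\begin{thmb}
For all $a$ outside a set of Hausdorff dimension at most $s$, exactly one of the following holds.
\begin{itemize}
\item[(i)] The map $f_a$ has between $1$ and $N$ attracting cycles, and the union of their basins has full Lebesgue measure.
\item[(ii)] All critical points of $f_a$ satisfy the Collet--Eckmann condition, and $f_a$ has an ergodic absolutely continuous invariant probability measure whose basin has full Lebesgue measure.
\end{itemize}
\end{thmb}

By Fubini's theorem, the same alternative holds almost everywhere in any finite-dimensional family of such maps that has the translation among its parameters. The monotone dependence on $a$ is essential to our proof, and we make no claim about maps with turning points. We do not determine the best $s$.

Sections~\ref{s:not} and~\ref{s:dist} contain notation and distortion estimates. In Section~\ref{s:tongues} we relate returns of critical orbits to tongues, and in Section~\ref{s:excl} we define the excluded parameters. Theorem~A is proved in Sections~\ref{s:one} and~\ref{s:two}, and Theorem~B in Section~\ref{s:B}.

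Let us describe the method. There is no starting parameter. We exclude $a$ if, at a positive proportion of scales, it is unusually close to a critical relation or lies next to a tongue of comparable size. The main step (Proposition~\ref{p:main}) shows that for the remaining parameters the critical values of an iterate cannot cluster near the orbit under study. For each size we look at the earliest pair of critical values that are so close and come from the same critical point. Being earliest gives Koebe space. The pair then produces one of the two excluded events or a large gain of expansion, and such gains can be counted.

Several ingredients have earlier sources. The positivity of the parameter derivative is used in \cite{BMR}. Lemma~\ref{l:cascade} uses the shortest interval argument familiar from real bounds \cite{Sw,Mar,vSV}. Windows near saddle-node bifurcations were used for measure estimates in \cite{BSvS}. Proposition~\ref{p:close} is in the spirit of the counting in \cite{Ts,GS}, and Proposition~\ref{p:porous} is a mean porosity argument \cite{KR}. Section~\ref{s:two} adapts the bound periods and essential returns of \cite{BC}, and the invariant measure is constructed as in \cite{ABV}.

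\section{Notation}\label{s:not}

We work on the line, where $F_a$ is a homeomorphism. We write $g_i=F_a^{-i}$, and for an interval $U$ we put
\[
U_i=g_i(U),\qquad \Sigma_n(U)=\sum_{i=0}^{n-1}\frac1{|U_i|},\qquad
\ord_n(U)=\sum_{i=1}^n\#(U_i\cap\Cr).
\]
The endpoints of $[x,y]$ may come in either order, and $B(y,r)=[y-r,y+r]$. Let $\ell_0$ and $\ell$ be the smallest and the largest of the $\ell_c$, and let $\omega=1/(4\max F')$. Since $d\ge2$,
\begin{equation}\label{e:short}
|U|\le1\quad\Longrightarrow\quad |U_i|\le1-4\omega\ \text{ for all } i\ge1 .
\end{equation}

The constants $C\ge1$ and $\theta\in(0,1]$ may change from line to line. They depend only on $F$, and on $K$ when a statement involves such a number. The exponent $\alpha\ge1$ depends only on $F$. Constants $C_a$ may depend on $a$ and on the point $x_0$ below.

Fix $x_0\in\R$. The points of $\Cr\cup(x_0+\Z)$ are called \emph{sources}; there are at most $N+1$ of them modulo $1$. A parameter is \emph{generic} if $f_a$ has no neutral cycle and no positive iterate of a source lies in $\Cr$.

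\begin{lemma}
All but countably many parameters are generic.
\end{lemma}

\begin{proof}
We have $\partial_aF_a^q\ge1$ for $q\ge1$, so each relation $F_a^q(x)=c$ has one solution. For the same reason, $F_a^q(x)=x+k$ defines a function $a=\psi(x)$. Neutral cycles correspond to zeros of $\psi'$, and $\psi$ is $C^3$ near them. At a non-isolated zero, $F_a^q$ would agree with a translation to third order, contrary to $SF_a^q<0$.
\end{proof}

From now on the parameter denoted by $a$ is generic. A point is \emph{free} if it is not in the basin of an attracting cycle. The free points form a closed set. Choose $\omega_a\in(0,\omega/2]$ such that the orbits of the non-free critical points stay at distance more than $\omega_a$ from this set.

Orbits of the maps $F_a^q-k$, $k\in\Z$, are monotone. Hence a point with a bounded orbit under such a map is either a repelling fixed point or not free.

Put
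\[
A_n(x)=\partial_aF_a^n(x)=\sum_{i=0}^{n-1}(F_a^i)'(F_a^{n-i}(x)),\qquad
X_n(x)=\max_{1\le k\le n}A_k(x).
\]

\begin{lemma}\label{l:time}
If $x$ is free, then $n\le CX_n(x)^\alpha$. In particular, $X_n(x)\to\infty$.
\end{lemma}

\begin{proof}
Write $\xi_k=F_a^k(x)$ and $X=X_n(x)$. We have $A_{k+1}=F'(\xi_k)A_k+1$, and $F'$ is H\"older with some exponent $\gamma>0$. So for $t=C^{-1}X^{-1-1/\gamma}$ and $1\le k<n$,
\[
F_a(B(\xi_k,tA_k))\subset B(\xi_{k+1},tA_{k+1}-t/2).
\]
If $n>CX/t$, there are $j<k\le n$ and $m\in\Z$ with $|A_k-A_j|\le1/4$ and $|\xi_k-\xi_j-m|\le t/4$. Then $F_a^{k-j}-m$ maps $B(\xi_j,tA_j)$ into itself. Moreover $A_k\ge(F_a^{k-j})'(\xi_j)A_j+1$, so $\xi_j$ is not a repelling fixed point. Thus $x$ is not free.
\end{proof}

\section{The distortion lemmas}\label{s:dist}

By non-flatness, for all intervals $W\subset U$,
\begin{equation}\label{e:step}
\max_UF'\le C\frac{|F(U)|}{|U|},\qquad
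\frac{|F(W)|}{|F(U)|}\ge\frac1C\Big(\frac{|W|}{|U|}\Big)^{\ell}.
\end{equation}
We use two standard consequences of $SF<0$ (see \cite{MS}). First,
\begin{equation}\label{e:two}
F'(x)F'(y)\le C\Big(\frac{F(x)-F(y)}{x-y}\Big)^2,
\end{equation}
and one may take $C=1$ if $[x,y]\cap\Cr=\emptyset$. Second, if $\ord_i(V)=0$, then $u=(g_i')^{-1/2}$ satisfies $u''=-\frac12(Sg_i)u$, so it is positive and concave on $V$. This gives the Koebe estimate $|(\log g_i')'(y)|\le2/\dist(y,\partial V)$.

\begin{definition}
An interval $U$ is \emph{$(K,n)$-regular}, where $K\ge1$, if its $|U|/K$-neighborhood $V$ satisfies $\ord_n(V)\le K$.
\end{definition}

Subintervals of $U$ are then $(K,n)$-regular, and the $|U|/2K$-neighborhood $U^*$ of $U$ is $(4K,n)$-regular. We divide $\{0,\dots,n\}$ into at most $K+1$ \emph{blocks} of consecutive integers, starting a new block at each $i\ge1$ for which $U_i^*$ meets $\Cr$.

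\begin{lemma}\label{l:holder}
Let $U$ be $(K,n)$-regular, $W\subset U$ an interval, and $0\le i\le n$. Then $U_i$ is $(C,n-i)$-regular and
\[
\frac1C\frac{|W|}{|U|}\le\frac{|W_i|}{|U_i|}\le C\Big(\frac{|W|}{|U|}\Big)^\theta .
\]
\end{lemma}

\begin{proof}
Write $g_i$ as a composition of at most $K$ single steps and $K+1$ maps to which the Koebe estimate applies. Each factor satisfies the displayed inequalities on a regular interval, by \eqref{e:step} or by Koebe. Applying them to a slightly larger interval shows that the factor preserves regularity. Now compose the estimates.
\end{proof}

The next lemma passes from the phase space to the parameter space without assuming any expansion.

\begin{lemma}\label{l:pert}
Let $U$ be $(K,n)$-regular. Suppose that $x\in U_n$ and $F_{a+t}^n(x)\in U$, and put $x_i=F_{a+t}^{n-i}(x)$. Then $x_i\in U_i$ for $0\le i\le n$, and
\[
|t|\le\frac C{\Sigma_n(U)},\qquad (F_{a+t}^i)'(x_i)\le C\frac{|U|}{|U_i|},\qquad
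\partial_tF_{a+t}^n(x)\le C|U|\Sigma_n(U).
\]
\end{lemma}

\begin{proof}
Since $x_{i-1}=F_a(x_i)+t$, the sequence $F_a^i(x_i)$ is monotone. Its first and last terms are in $U$, so $x_i\in U_i$. In particular $|t|\le|U_i|$ for $i<n$.

On a block $[i_0,i_1]$ put $y_i=F_a^{i-i_0}(x_i)$ and $\phi_i=-\log g_{i-i_0}'$. By Koebe, the $\phi_i$ are Lipschitz on $U_{i_0}$ with constant $C/|U_{i_0}|$. The sequence $y_i$ is monotone in $U_{i_0}$, and $|y_i-y_{i+1}|\ge C^{-1}|t||U_{i_0}|/|U_i|$ for $i_0\le i<i_1$. Summing over $i$ and over the blocks gives the first inequality.

For $i$ in the block, the chain rule gives
\[
\sum_{i_0<j\le i}\log F'(x_j)=\phi_i(y_i)+\sum_{i_0<j<i}\big(\phi_j(y_j)-\phi_j(y_{j+1})\big).
\]
As the $y_j$ are monotone, this is at most $\log(|U_{i_0}|/|U_i|)+C$. At the first index $j\ge1$ of a block, $F'(x_j)\le C|U_{j-1}|/|U_j|$ by \eqref{e:step}. Multiplying gives the second inequality, and summing it over $i<n$ gives the third.
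\end{proof}

It is important that the exponent in the following lemma does not depend on $K$.

\begin{lemma}\label{l:speed}
Let $y=F_a^n(x)$, $X_n(x)\le X$, $\rho\le1/2$ and $1\le m\le n$. If $\ord_m(B(y,\rho))\le K$, then
\[
\Sigma_m(B(y,\rho/2))\le C(X/\rho)^\alpha,\qquad X_m(g_m(z))\le C(X/\rho)^\alpha
\]
for every $z\in B(y,\rho)$.
\end{lemma}

\begin{proof}
Let $U=B(y,\rho/2)$. On a block $[i_0,i_1]$, the ratio $|U_{i_0}|/|U_i|$ is comparable to $(F_a^{i-i_0})'(g_i(y))$. For $i<m$ these are distinct terms of $A_{n-i_0}(x)$, so the block contributes at most $CX/|U_{i_0}|$ to $\Sigma_m(U)$. If $i_1<m$, then $U^*_{i_1+1}$ meets $\Cr$, so
\[
|U_{i_1+1}|^{\ell_0}\ge|U_{i_1}|/C\ge|U_{i_0}|/(CX).
\]
By induction, $|U_{i_0}|\ge C^{-1}\min(\rho,X^{-1/(\ell_0-1)})$ for every block. This proves the first bound.

Let $0\le j\le i<m$. By Lemma~\ref{l:holder}, the third of $U$ farthest from $z$ contains a point $w$ with $(F_a^{i-j})'(g_i(w))\ge C^{-1}|U_j|/|U_i|$. The interval $W=[w,z]$ contains a sixth of $U$, and $|W_j|\le1$. Multiplying \eqref{e:two} along the orbit, we get
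\[
(F_a^{i-j})'(g_i(z))\le C\frac{|W_j|^2}{|W_i|^2}\frac{|U_i|}{|U_j|}\le\frac C{|U_i||U_j|}.
\]
Hence $X_m(g_m(z))\le C\Sigma_m(U)^2$, and it remains to enlarge $\alpha$.
\end{proof}

\section{Centers and tongues}\label{s:tongues}

A \emph{center of order $q\ge1$} of a source $x$ is a parameter $a_*$ with $F_{a_*}^q(x)\in\Cr$. Centers with different orders, or with different sources modulo $1$, are counted as distinct.

\begin{definition}
Such a center has \emph{depth $\nu$ at scale $h\le1$} for $a$ if $|a-a_*|\le2^{-\nu}h$ and $B(a,h)$ contains at most $4N$ centers of $x$ of order at most $q$.
\end{definition}

A center of depth $\nu$ also has every smaller depth.

\begin{lemma}\label{l:center}
Let $U$ be $(K,q)$-regular, with $|U|<1$ and $\ord_q(U)\le3N$. Let $x$ be a source such that $F_a^q(x)$ lies in $U$, at distance at least $|U|/K$ from $\partial U$ and at most $\sigma|U|$ from a critical point $c\in U$. Then the center defined by $F_{a_*}^q(x)=c$ has depth $\theta\log_2(1/\sigma)-C$ at scale $1/(C\Sigma_q(U))$.
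\end{lemma}

\begin{proof}
By the last inequality of Lemma~\ref{l:pert}, $F_{a+t}^q(x)$ stays in $U$ for $|t|\le1/(C\Sigma_q(U))$. A center of order $q'\le q$ in this range therefore maps $x$ to a critical point in $U_{q-q'}$, and is determined by $q'$ and that point. There are at most $N+3N$ possibilities. Lemma~\ref{l:pert} applied to $W=[c,F_a^q(x)]$, together with Lemma~\ref{l:holder}, gives $|a-a_*|\le C/\Sigma_q(W)\le C\sigma^\theta/\Sigma_q(U)$.
\end{proof}

The function $\Theta_a(x)=\lim_nF_a^n(x)/d^n$ is continuous and nondecreasing in $x$ and in $a$. It satisfies $\Theta_a(x+1)=\Theta_a(x)+1$ and $\Theta_a\circ F_a=d\,\Theta_a$. We call $\tau=k/(d^q-1)$ the \emph{angle} of the map $G=F_a^q-k$. We say that $G$ is \emph{primitive} if $\tau$ has exact period $q$ under multiplication by $d$ modulo $1$. The $G$-orbit of $x$ is bounded if and only if $\Theta_a(x)=\tau$. For $c\in\Cr$, the \emph{tongue} of $c$ and $G$ is the interval
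\[
T=\{a':\Theta_{a'}(c)=\tau\}.
\]
It has length at most $1$. The points $c$ and $c+1$ have the same tongues, and distinct tongues of $c$ are disjoint. If $c$ is free, then $a$ lies in none of them. Tongues of different critical points modulo $1$ are counted as distinct.

\begin{lemma}\label{l:tongue}
Let $U$ be a $(K,q)$-regular interval containing $c+k$ and $F_a^q(c)$, with $|U|\le1$ and $|U_q|\ge|U|/K$. Then the tongue of $c$ and $F_a^q-k$ satisfies
\[
\dist(a,T)\le C/\Sigma_q(U),\qquad |T|\ge1/(C\Sigma_q(U)).
\]
\end{lemma}

\begin{proof}
The parameter $a_*$ with $F_{a_*}^q(c)=c+k$ lies in $T$, so Lemma~\ref{l:pert} gives the first bound. For a small constant $\kappa$ we have $W=B(c,\kappa|U|)\subset U_q^*$. Let $x\in W$ and $|a'-a_*|\le\kappa^2/\Sigma_q(U)$. Note that $|U_{q-1}|\ge|U|^{\ell_c}/C$. As long as $F_{a'}^q(x)\in U^*$, Lemma~\ref{l:pert} gives
\[
\partial_xF_{a'}^q(x)\le CF'(x)\frac{|U|}{|U_{q-1}|}\le C\kappa^{\ell_c-1},\qquad
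\partial_{a'}F_{a'}^q(x)\le C|U|\Sigma_q(U).
\]
By continuity along the segment from $(c,a_*)$, we get $|F_{a'}^q(x)-c-k|\le C(\kappa^{\ell_c}+\kappa^2)|U|$. For small $\kappa$ this gives $F_{a'}^q(W)\subset W+k$, so $a'\in T$.
\end{proof}

The next lemma deals with slow passage near a saddle-node. Let $G=F_a^q-k$ be primitive, and suppose that $a$ is not in the tongue $T$ of $c$ and $G$. The points $x_j=G^j(c)$ form a monotone sequence. It is unbounded as $j\to+\infty$, and converges to a fixed point $p$ as $j\to-\infty$. For $t\ge0$ put
\[
Y_t=F_a^t[p,c],\qquad I_t=F_a^t[c,G(c)].
\]
We call $Y_t\cup I_t$ the \emph{hull} of $I_t$. It is an integer translate of $Y_{t+q}$.

\begin{lemma}\label{l:cascade}
Suppose that $|I_m|\le\sigma|Y_m\cup I_m|$ with $\sigma\le1/2$, and that $|I_{m'}|\le\omega$ for some $m'\ge m+2q$. Then $\dist(a,T)\le C\sigma^\theta|T|$.
\end{lemma}

\begin{proof}
We may assume $G(c)>c$. Let $P$ be the union of the integer translates of the forward orbit of $p$. It has exactly $q$ points modulo $1$, and $F_a(P)\subset P$.

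We claim that the interior of $Y_t$ misses $P$ for $t\le m'$. It suffices to treat $t=m'$. Put $H=F_a^q-d^{m'}k$. If the claim fails, iterating $H$ gives a point $x\in P\cap H^{-1}(I_{m'})$. Then $H(x)-x$ is a positive integer. But by \eqref{e:short} it is at most $|H^{-1}(I_{m'})|+|I_{m'}|<1$.

Thus the translates of the $Y_t$, $m+q<t\le m+2q$, lie one in each gap of $P$. Let $Y_{t_0}$ be the shortest of them, and let $V$ be the closure of the union of its gap and the two adjacent gaps. Then $V$ contains the $|Y_{t_0}|$-neighborhood of $Y_{t_0}$. For $i\le t_0$, the interval $V_i$ contains at most four points of $P$, one of which is $F_a^{t_0-i}(p)$. So during $q$ consecutive values of $i$, each critical point modulo $1$ is met at most eight times. With $j=\lfloor m/q\rfloor$, it follows that $Y_{t_0}$ is $(24N,t_0-jq)$-regular.

Put $U=[p,x_{j+1}]+k$ and $W=[x_j,x_{j+1}]+k$. For $0\le i\le q$, the interval $U_i$ is an integer translate of $Y_{(j+1)q-i}$. Apply Lemma~\ref{l:holder} from time $m+q$ back to time $(j+1)q$. We find that $U$ is $(C,q)$-regular, that $|W|\le C\sigma^\theta|U|$, and that $|U_q|=|U\setminus W|\ge|U|/C$. By Lemma~\ref{l:tongue}, $|T|\ge1/(C\Sigma_q(U))$.

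Choose $t<0$ with $F_{a+t}^q(x_j)=x_j+k$. By Lemma~\ref{l:pert},
\[
|t|\le C/\Sigma_q(W)\le C\sigma^\theta/\Sigma_q(U).
\]
If $F_{a+t}^q(c)\ge c+k$, then $F_{a+t}^q-k$ maps $[c,x_j]$ into itself, so $a+t\in T$. Otherwise $F_{a_*}^q(c)=c+k$ for some $a_*\in[a+t,a]$. In both cases $\dist(a,T)\le|t|$.
\end{proof}

\section{Parameter exclusion}\label{s:excl}

We say that a property holds for \emph{typical} $a$ if it holds outside a set whose Hausdorff dimension is bounded by a number less than $1$ that does not depend on $x_0$. We shall impose only finitely many such properties.

\begin{proposition}\label{p:close}
For every $\beta>0$ there is $\nu_0$ such that the following holds for typical $a$ and all large $Z$. If distinct centers have depths $\nu_i\ge\nu_0$ at scales $h_i$, with $2^{-\nu_i}h_i\ge1/Z$, then $\sum\nu_i\le\beta\log Z$.
\end{proposition}

\begin{proof}
Let $Q=2^r$ be large and $\nu_0=8r$. Let $J$ be a $Q$-adic interval of length $Q^{-j}$. Say that a center of $x$ of order $q$ \emph{serves} $J$ if it is within $Q^{-j-1}$ of some $a'\in J$ for which $B(a',2Q^{-j})$ contains at most $4N$ centers of $x$ of order at most $q$. Each such ball contains all the centers serving $J$. So $4N+1$ centers of one source cannot serve $J$, as one sees by considering one of largest order. Thus at most $N_1=4N(N+1)$ centers serve $J$. Mark those of the $Q$ children of $J$ that contain a point within $Q^{-j-1}$ of one of them. At most $3N_1$ children are marked.

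Let $n=\lceil\log_QZ\rceil$. The $i$-th center in the statement marks the interval of length $Q^{-j-1}$ containing $a$ whenever $2Q^{-j}\le h_i$ and $Q^{-j-1}\ge2^{-\nu_i}h_i$. This holds for at least $\nu_i/2r$ values of $j\in[0,n)$. If $\sum\nu_i>\beta\log Z$ and $Z$ is large, then at least $\beta'n$ of the first $n$ intervals containing $a$ are marked, where $\beta'=\beta/4N_1$. In a unit interval, such parameters are covered by
\[
2^n(3N_1)^nQ^{(1-\beta')n}\le Q^{(1-\beta'/2)n}
\]
intervals of length $Q^{-n}$, provided $Q$ is large. The parameters for which this happens for infinitely many $n$ form a set of dimension at most $1-\beta'/2$.
\end{proof}

\begin{proposition}\label{p:porous}
For every $\beta>0$ and $K\ge1$, the following holds for typical $a$ and all large $Z$. If distinct tongues $T_i$ of free critical points and numbers $\nu_i\ge1$ satisfy $\dist(a,T_i)\le K2^{-\nu_i}|T_i|$ and $2^{-\nu_i}|T_i|\ge1/Z$, then $\sum\nu_i\le\beta\log Z$.
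\end{proposition}

\begin{proof}
It suffices to treat the tongues of one critical point $c$. At least $\nu_i/2$ integer powers $t$ of $2$ satisfy $K2^{-\nu_i}|T_i|\le t\le K|T_i|$, and for these $|T_i\cap B(a,2t)|\ge t/K$. By disjointness, each $t$ arises from at most $4K$ tongues.

Consider the dyadic grid and its translate by $1/3$. For $t\le1/16$, the ball $B(a,2t)$ lies in an interval $J$ of length $16t$ of one of these grids. Fix $Q=2^r\ge32K$. For $t$ as above, $J$ is \emph{lacunary}: one of its $Q$ equal parts lies in a tongue of $c$.

Suppose that the conclusion fails for arbitrarily large $Z$. Choosing a grid and a residue class of generations modulo $r$, we obtain a $Q$-adic grid with the following property. For infinitely many $n$, at least $\beta'n$ of the first $n$ intervals containing $a$ are lacunary, where $\beta'=\beta'(\beta,K,N)>0$.

Give unit mass to an initial interval. Repeatedly divide the mass of each interval equally among those of its children that are not contained in a tongue of $c$. Since $a$ lies in no such tongue, for $n$ as above its interval of generation $n$ has mass at least $Q^{-n}(1-1/Q)^{-\beta'n}$. There are at most $Q^n(1-1/Q)^{\beta'n}$ such intervals, which gives a dimension bound less than $1$.
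\end{proof}

\section{Part I of the proof of Theorem A}\label{s:one}

A point $z$ is a \emph{singular value of order $m\ge1$ and type $c$} if $g_m(z)\in c+\Z$, where $c\in\Cr$. For generic $a$ the order is unique, and $\ord_n(U)$ counts the singular values in $U$ of order at most $n$. An interval $\Omega$ with $|\Omega|\le\omega$ contains at most one singular value of each order and type.

A \emph{pair} is an interval $[z,z']\subset\Omega$ whose endpoints are singular values of the same type, of orders $m<m+q$. We call $m+q$ its \emph{top order}. Write $c=g_m(z)$ and $g_{m+q}(z')=c+e$, and put
\[
G=F_a^q+d^qe,\qquad H=F_a^m\circ G\circ g_m .
\]
Then $[z,z']=I_m$ in the notation of Lemma~\ref{l:cascade}, $H(z)=z'$, and $H^{-1}=g_q-d^me$. If $m>jq$, then $H^{-j}(z)$ is a singular value of the same type and of order $m-jq$. The \emph{tongue of the pair} is that of $c$ and $G$, and the pair is \emph{primitive} if $G$ is.

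\begin{lemma}\label{l:pairs}
\textup{(a)} A pair is primitive if it contains no singular value of its own type and of intermediate order.

\textup{(b)} Suppose that two primitive pairs of a free type have the same tongue, and that their lower orders are $m_1<m_2$. Then they have the same $q$, we have $m_1\equiv m_2\pmod q$, and the first pair lies in the hull of the second.
\end{lemma}

\begin{proof}
(a) If the angle has period $q_0<q$, then $G$ is an iterate of $G_0=F_a^{q_0}-k_0$, where $k_0(1+d^{q_0}+\dots+d^{q-q_0})=-d^qe$. Hence $d^q$ divides $k_0$. So $F_a^m(G_0(c))$ is a singular value of type $c$ and order $m+q_0$ between $z$ and $z'$.

(b) Use the index $i=1,2$ for the two pairs. The angles of the $G_i$ satisfy $\tau_1-\tau_2=c_1-c_2\in\Z$, so the periods agree. The maps $H_i^{-1}$ differ by an integer, and each sends a point of $\Omega$ into $\Omega$. By \eqref{e:short} they coincide. The angle of $H_1=H_2$ is $\tau=d^{m_1}\tau_1=d^{m_2}\tau_2$, so $m_1\equiv m_2\pmod q$.

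The number $\delta=\Theta_a(c_i)-\tau_i$ is nonzero and independent of $i$. At the endpoints of the first pair, $\Theta_a-\tau$ equals $d^{m_1}\delta$ and $d^{m_1+q}\delta$. At the endpoints of the hull of the second, it equals $0$ and $d^{m_2+q}\delta$. Since $\Theta_a$ is monotone, the inclusion follows.
\end{proof}

\begin{proposition}\label{p:main}
Let $0<\eta<1$. For typical $a$, every free source $x$ and all large $n$,
\[
\ord_n\big(B(F_a^n(x),X_n(x)^{-\eta})\big)\le2N .
\]
\end{proposition}

\begin{proof}
We shall choose a large $L$ and then a large $M$, depending only on $F$ and $\eta$. Suppose that the inequality fails for some $n$, and write $y=F_a^n(x)$ and $X=X_n(x)$. We derive a contradiction when $n$, and hence $X$, is large in terms of $a$, $L$ and $M$.

Choose an interval $\Omega$ between $B(y,\omega_a/2)$ and $B(y,\omega_a)$ whose endpoints are at distance at least $\omega_a/8Nn$ from all singular values of order at most $n$. All types that occur in $\Omega$ are free. Put $\Delta(z)=\dist(z,\partial\Omega)$. By Lemma~\ref{l:time}, $\Delta\ge X^{-\alpha-1}$ at those singular values.

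\smallskip
\emph{Step 1. How long each critical orbit is followed.} Put $\alpha_1=\alpha(\alpha+3)+1$. Assign to each source $v$ modulo $1$ an integer $n_v\in[0,n]$, with $n_x=n$, so that whenever $n_v>0$,
\[
X_{n_v}(v)\le X^{\alpha_1^{j(v)}},\qquad\text{where } j(v)=\#\{v':n_{v'}>n_v\}.
\]
This is possible, by taking $n_v=0$ for $v\ne x$. Choose an assignment with the largest sum. A singular value in $\Omega$ of type $c$ is \emph{admissible} if its order is at most $n_c$.

Let $w$ be an admissible singular value of order $m$, or let $w=y$ and $m=n$. Suppose that $B(w,\rho)\subset\Omega$, that $\rho\ge X^{-\alpha-2}$, and that this ball contains at most $K$ admissible singular values of order less than $m$, where $K\le N(4L+1)$. We claim:
\begin{equation}\label{e:closed}
\text{all singular values in $B(w,\rho)$ of order less than $m$ are admissible.}
\end{equation}
Otherwise take a non-admissible one of least order $m'$, and let $c$ be its type. Then $\ord_{m'}(B(w,\rho))\le K+N$. If $v$ is the source of $w$, Lemma~\ref{l:speed} gives $X_{m'}(c)\le X^{\alpha_1^{j(v)+1}}$. We have $n_c<m'<n_v$. Raising $n_c$ to $m'$ makes $j(c)\ge j(v)+1$, and does not decrease $j$ for any other source. This contradicts maximality and proves \eqref{e:closed}. With $\alpha_2=\alpha_1^{N+1}$, Lemma~\ref{l:speed} now gives
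\begin{equation}\label{e:sum}
\ord_m(B(w,\rho))\le K+N,\qquad \Sigma_m(B(w,\rho/2))\le X^{\alpha_2}.
\end{equation}
We put $Z=X^{\alpha_2+2}$.

\smallskip
\emph{Step 2. The earliest pair of each size.} For a pair $I$ put $\|I\|=|I|/\dist(I,\partial\Omega)$. By \eqref{e:sum} with $K=N$, the ball $B(y,X^{-\eta})$ must contain more than $N$ admissible singular values. So there is an admissible pair with $\|I\|\le X^{-\eta/2}$. Let $\calr$ be the set of numbers $r=L^{-i}$ with $i\ge2$ and $r\ge X^{-\eta/2}$. Then
\[
\#\calr\ge\frac{\eta\log X}{3\log L}.
\]

For $r\ge X^{-\eta/2}$, choose an admissible pair $I(r)$ with $\|I(r)\|\le r$ whose top order $n(r)$ is as small as possible. It is primitive by Lemma~\ref{l:pairs}(a). Let $r\in\calr$, let $w$ be the endpoint of $I(r)$ of order $n(r)$, and put
\[
\rho=r\Delta(w),\qquad V=B(w,L\rho),\qquad V'=B(w,L\rho/4).
\]
Two admissible singular values in $V$ of the same type and of orders less than $n(r)$ are more than $\rho/2$ apart. Hence \eqref{e:closed} and \eqref{e:sum} apply to $V$, with $K=N(4L+1)$.

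We put $r$ in $\calr_1$ if $V'$ does not contain three singular values of the same type and of orders less than $n(r)$. Otherwise, choose such a type, and let $z_0,z_1,z_2$ be its singular values in $V'$ with the three lowest orders $m_0<m_1<m_2$. Then $P(r)=[z_1,z_2]$ is primitive. Both $[z_0,z_1]$ and $P(r)$ are admissible and have $\|\cdot\|\le Lr$. Therefore
\begin{equation}\label{e:range}
r<\|P(r)\|\le Lr,\qquad n(Lr)\le m_1<m_2<n(r).
\end{equation}
We put $r$ in $\calr_2$ if $|g_{m_2}(P(r))|\ge|g_{m_1}(P(r))|/M$, and in $\calr_3$ otherwise. We obtain a contradiction by showing that each of the three classes has at most $\#\calr/4$ elements.

\smallskip
\emph{Step 3. The class $\calr_1$ gives deep centers.} Here $\ord_{n(r)}(V')\le3N$. Thus $V''=B(w,L\rho/8)$ is $(3N,n(r))$-regular, and the constants in this step do not depend on $L$. Let $I=I(r)=[z,w]$ have orders $m$ and $m+q$.

First we show that $m\le2q$. Let $J$ be $I$ or $H^{-1}(I)$, and suppose that the concentric triple $3J$ lies in $V''$. By Lemma~\ref{l:holder}, $H^{-1}(3J)$ contains the $|H^{-1}(J)|/C$-neighborhood of $H^{-1}(J)$, and $H^{-1}(J)$ is adjacent to $J$. If $|H^{-1}(J)|>2C|J|$, it follows that $H(3J)\subset3J$. This is impossible, because $z\in J$ is of a free type. Applying this twice, we find that $H^{-1}(z)$ and $H^{-2}(z)$ are within $C\rho$ of $w$, so they lie in $V'$ if $L$ is large. If $m>2q$, these points and $z$ contradict $r\in\calr_1$.

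By Lemma~\ref{l:pairs}(b), each tongue therefore belongs to at most two of the pairs $I(r)$, $r\in\calr_1$. For each tongue keep a pair that occurs most often. The retained pairs account for at least half of $\calr_1$.

Suppose that a retained pair $I$ occurs $\mu$ times, and take the largest of the corresponding $r$. Then $|I|/|V''|\le4L^{-\mu}$. Apply Lemma~\ref{l:center} to $U=g_m(V'')$, the source $g_{m+q}(w)$ and the critical point $g_m(z)$. For large $L$ we get a center of depth $\theta_1\mu\log L$ at a scale at least $X^{-\alpha_2}/C$, where $\theta_1\in(0,1]$ depends only on $F$. This center lies in the tongue of $I$, so different retained pairs give distinct centers. Also $L^\mu\le X$.

Fix $\beta=\eta\theta_1/(24(\alpha_2+2))$, and then take $L$ so large that $\theta_1\log L\ge\nu_0$. Proposition~\ref{p:close} gives $\frac12\theta_1\#\calr_1\log L\le\beta\log Z$. Hence $\#\calr_1\le\#\calr/4$. We also require $L\ge4$ and $L^\theta\ge2$, with $\theta$ from Lemma~\ref{l:cascade}. Now $L$ is fixed.

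\smallskip
\emph{Step 4. The class $\calr_3$ gives expansion.} For $c\in\Cr$, let $\gamma_c(m)$ be the minimum of $1$ and the distance from $c$ to the set
\[
\{u:F_a^j(u)\in c+\Z\text{ for some }0<j<m\}.
\]
It is nonincreasing in $m$ and depends only on $c$ modulo $1$. Let $P=P(r)$ have type $c$. The endpoints of $g_{m_2}(P)$ show that $\gamma_c(m_2)\le|g_{m_2}(P)|$. The ball $B(z_1,\rho/2)$ contains no singular value of type $c$ and order less than $m_1$, and $|P|\ge\rho/2$. So Lemma~\ref{l:holder} and \eqref{e:sum} give
\[
\gamma_c(m_1)\ge|g_{m_1}(P)|/C_L,\qquad \gamma_c(m_1)\ge1/Z,
\]
where $C_L$ depends only on $F$ and $L$. For $r\in\calr_3$ we get $\gamma_c(m_2)\le(C_L/M)\gamma_c(m_1)$. By \eqref{e:range}, the ranges $[m_1,m_2]$ for different $r$ are disjoint. Thus
\[
\#\calr_3\le N\Big(1+\frac{\log Z}{\log(M/C_L)}\Big).
\]
We fix $M$ so large that this is at most $\#\calr/4$.

\smallskip
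\emph{Step 5. The class $\calr_2$ gives large tongues.} Let $T$ be the tongue of $P(r)$, where $r\in\calr_2$. Lemma~\ref{l:tongue} applies to $U=g_{m_1}(P(r))$ and the critical point $g_{m_2}(z_2)$. With \eqref{e:sum} it gives
\[
\dist(a,T)\le C_{L,M}|T|,\qquad |T|\ge X^{-\alpha_2-1}.
\]

Suppose that $T$ occurs for exactly $\mu$ elements $r_1>\dots>r_\mu$ of $\calr_2$, and that $\mu\ge4$. Write $P(r_{\mu-1})=I_m$, and let $\Delta$ be its distance to $\partial\Omega$. By \eqref{e:range} and Lemma~\ref{l:pairs}(b), $P(r_\mu)$ is a translate of $I_{m'}$ with $m'\ge m+2q$, and the hull of $I_m$ contains $P(r_1)$. If $\dist(P(r_1),\partial\Omega)\ge\Delta/2$, then $|P(r_1)|\ge r_1\Delta/2$. Otherwise the hull has length at least $\Delta/2$. Since $|I_m|\le Lr_{\mu-1}\Delta$, in both cases Lemma~\ref{l:cascade} applies with $\sigma=2L^{3-\mu}$.

So for every $\mu\ge1$ we have $\dist(a,T)\le K2^{-\mu}|T|$ with $K=K(L,M)$, and $2^{-\mu}|T|\ge1/Z$. Proposition~\ref{p:porous}, with a sufficiently small $\beta$, gives $\#\calr_2\le\#\calr/4$. This completes the proof.
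\end{proof}

\section{Part II of the proof of Theorem A --- the exponential growth}\label{s:two}

For a free source $x$ we write
\[
\xi_n=F_a^n(x),\qquad D_n=(F_a^{n-1})'(\xi_1),\qquad \eps_n=\dist(\xi_n,\Cr).
\]
Let $R_n$ be the minimum of $\omega_a$ and the distance from $\xi_n$ to the singular values of order less than $n$. For generic $a$ these numbers are positive, and $A_n=\sum_{j=1}^nD_n/D_j$. We indicate the source when it is not $x$. Fix $\eta=1/(32\ell)$.

\begin{lemma}\label{l:poly}
For typical $a$, every free source and all $n\ge j\ge1$,
\[
\min(\eps_n,R_n)\ge X_n^{-\eta}/C_a,\qquad D_n/D_j\ge R_n/C,\qquad D_n\ge X_n^{1/4}/C_a .
\]
\end{lemma}

\begin{proof}
Write $X=X_n$, and apply Proposition~\ref{p:main} with a small $\eta'$. For large $n$, the interval $U=B(\xi_n,X^{-\eta'}/2)$ is $(2N,n)$-regular, and $\Sigma_n(U)\le X^{3\alpha}$ by Lemma~\ref{l:speed}. If $\eps_n\le X^{-2\eta'}$, then Lemma~\ref{l:center} gives a center of depth $\frac12\theta\eta'\log X$ at a scale at least $X^{-3\alpha}/C$. For large $n$ this is excluded by Proposition~\ref{p:close}, with $Z=X^{3\alpha+2}$ and $\beta$ small. So $\eps_n\ge X_n^{-2\eta'}/C_a$ for all $n$.

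If $R_n$ is attained at a singular value in $U$ of order $m<n$, then $\eps_{n-m}\le C(R_nX^{\eta'})^\theta$ by Lemma~\ref{l:holder}. Taking $\eta'(1+2/\theta)\le\eta$ proves the first inequality.

The second inequality follows from the Koebe estimate on $B(\xi_n,R_n/2)$, since the pullbacks of this ball have length at most $1$.

By non-flatness, $SF\le-1/C$. Therefore on the same ball
\[
Sg_{n-1}=-\sum_{i=1}^{n-1}(SF\circ g_i)(g_i')^2\ge\frac1C\sum_{j<n}(D_j/D_n)^2 .
\]
For $u=(g_{n-1}')^{-1/2}$, concavity on $B(\xi_n,R_n)$ bounds the integral of $|u''|/u$ over $B(\xi_n,R_n/2)$ by $C/R_n$. Hence $\sum_{j\le n}(D_j/D_n)^2\le C/R_n^2$. As $D_j\ge R_j/C\ge X^{-\eta}/C_a$, we get
\[
n\le C_aD_n^2X^{4\eta},\qquad A_n\le C_anD_nX^\eta\le C_aD_n^3X^{5\eta}.
\]
Apply this at a time $k\le n$ with $A_k=X_n$, and use $D_k\le C_aD_nX_n^\eta$. We obtain $X_n\le C_aD_n^3X_n^{8\eta}$, which gives the third inequality.
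\end{proof}

If $R_k<\omega_a$, choose a singular value $z$ of order $p<k$ with $|z-\xi_k|=R_k$. Then $c=g_p(z)$ is a free critical point. We call $j=k-p$ the \emph{parent} of $k$.

\begin{lemma}\label{l:parent}
For typical $a$, in this situation $X_p(c)\le C_a\eps_j^{-4\ell}$ and $D_k\le C_a\eps_j^{-8\ell}D_j$.
\end{lemma}

\begin{proof}
The function $u=(g_{p-1}')^{-1/2}$ is positive and concave in the interior of $B(\xi_k,R_k)\cup B(z,R_p(c))$. Moreover $u(z)^2=D_p(c)$ and $u(\xi_k)^2=D_k/D_{j+1}$. We have $u\ge u(z)/2$ on $[\xi_k,z]$, so
\[
\eps_j^\ell/C\le|F_a[c,\xi_j]|\le4R_k/D_p(c).
\]
With Lemma~\ref{l:poly} this gives the first bound. Also $u(\xi_k)\le u(z)(1+R_k/R_p(c))$. Thus $D_k/D_{j+1}\le C_aX_p(c)^2$, and the second bound follows.
\end{proof}

The following proposition completes the proof of Theorem~A.

\begin{proposition}\label{p:CE}
For typical $a$ and every free source, $\liminf_n\frac1n\log D_n>0$. Moreover, for some $r>0$ the set $\{k:R_k\ge r\}$ has positive lower density.
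\end{proposition}

\begin{proof}
Let $\delta>0$ be small in terms of $\omega_a$ and the constants $C_a$, and put $E_k=\log(1/\eps_k)$. A time $k$ is \emph{deep} if $\eps_k\le\delta$, and \emph{essential} if in addition $R_k\ge\sqrt{\eps_k}$. It is \emph{open} if it is not deep and has no deep parent. We use three facts.

First, if $k$ is deep but not essential, then it has a parent $j$, and $\eps_p(c)\le2\sqrt{\eps_k}$. By the last two lemmas, $\eps_p(c)\ge\eps_j^{4\ell\eta}/C_a$. So $E_k\le E_j/4+C_a$. For small $\delta$, it follows that $j$ is deep and
\begin{equation}\label{e:half}
E_k\le E_j/2 .
\end{equation}

Second, if $k$ is open and has a parent, then $X_p(c)\le C_a\delta^{-4\ell}$. So $p$ is bounded by Lemma~\ref{l:time}. Since $R_k=|F_a^p[c,\xi_j]|$ and $|\xi_j-c|>\delta$, there is $r=r(a,\delta)>0$ such that $R_k\ge r$ at all open times.

Third, let $k\le n$ be essential and $n$ large. Apply Lemmas~\ref{l:speed} and~\ref{l:center} to $U=B(\xi_k,\sqrt{\eps_k}/4)$. We get a center of order $k$ and depth $\theta E_k/4$ at a scale at least $X_n^{-3\alpha}$. Use Proposition~\ref{p:close} with $Z=X_n^{3\alpha+1}$ and a small $\beta$ depending only on $F$. If $\delta$ is small enough, then for all large $n$
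\begin{equation}\label{e:ess}
\sum_{k\le n\text{ essential}}E_k\le\frac{\log X_n}{100\ell}.
\end{equation}

Now $\delta$ is fixed. We prove by induction on $n$, for all free sources at once, that
\begin{equation}\label{e:ind}
n\le\kappa\log(2X_n)
\end{equation}
for a large constant $\kappa$. Enlarging $\kappa$ takes care of the $n$ for which \eqref{e:ess} is not yet available.

Define the \emph{shadow} of a deep time $j$ to be $[j,j+10\ell\kappa E_j]$. If $k\le n$ has a deep parent $j$, the induction hypothesis and Lemma~\ref{l:parent} give $k-j\le5\ell\kappa E_j$. By \eqref{e:half}, the shadow of a deep inessential time $k\le n$ lies in the shadow of its parent. So every non-open $k\le n$ lies in the shadow of an essential time. By \eqref{e:ess}, these shadows cover at most $\frac\kappa2\log X_n$ times.

The remaining times in $[1,n]$, say $n'$ in number, are open, and they form at most $1+\log X_n$ runs. We use Ma\~n\'e's theorem \cite{Ma}: for a $C^2$ circle map of degree $d\ge2$, a compact invariant set with no critical points and only repelling periodic points is expanding. Apply it to the free points whose orbits stay at distance at least $\delta$ from $\Cr$, after smoothing $F$ near $\Cr$ if necessary. By compactness, there are $\lambda>1$ and $c_1>0$ with $D_{k'}/D_k\ge c_1\lambda^{k'-k}$ for every run $[k,k']$. At the start of a run, $D_k/D_j\ge r/C$ for all $j\le k$, by Lemma~\ref{l:poly}. Multiplying up to the end of the last run, we get
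\[
X_n\ge c_2^{\,1+\log X_n}\lambda^{n'},
\]
where $c_2>0$ and $\lambda$ do not depend on $\kappa$. So $n'\le\frac\kappa2\log(2X_n)$ if $\kappa$ is large. This proves \eqref{e:ind}. By Lemma~\ref{l:poly}, $D_n\ge e^{n/4\kappa}/C_a$.

It remains to count the open times. If $k$ is not open, following parents leads to an essential time $j\le k$. By Lemma~\ref{l:parent} and \eqref{e:half}, $\log D_k\le\log D_j+18\ell E_j$. Start at $n$ and move backwards, from an open $k$ to $k-1$, and from a non-open $k$ to $j-1$. If $o_n$ is the number of open times up to $n$, this gives
\[
\log D_n\le o_n\log\max F'+19\ell\sum_{j\le n\text{ essential}}E_j .
\]
By \eqref{e:ess}, the last term is at most $\frac15\log X_n$, while $\log D_n\ge\frac14\log X_n-C_a$. With \eqref{e:ind} we conclude that $\liminf o_n/n>0$.
\end{proof}

\section{Proof of Theorem B}\label{s:B}

\begin{proof}[Proof of Theorem~B]
Let $s<1$ be the dimension bound in Proposition~\ref{p:CE}; it does not depend on $x_0$. Consider the Borel set of pairs $(a,x_0)$ for which $x_0$ is free and the conclusion of that proposition fails for $x_0$. Let $\mathcal B$ be the set of $a$ whose section has positive Lebesgue measure. If $\dim_H\mathcal B>s$, Frostman's lemma gives a probability measure on $\mathcal B$ that vanishes on all sets of dimension at most $s$. This contradicts Fubini's theorem, so $\dim_H\mathcal B\le s$.

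Fix $a\notin\mathcal B$ without neutral cycles such that every free critical point is Collet--Eckmann. Let $\Lambda\subset\R/\Z$ be the set of free points. For almost every $x\in\Lambda$, the derivative $(f_a^k)'(x)$ tends to infinity. Moreover, there are $r>0$ and a set of \emph{good} times $k$ of positive lower density, at which $f_a^k$ maps a neighborhood of $x$ onto $B(f_a^k(x),r)$ with universally bounded distortion.

By Singer's theorem (see \cite{MS}), every attracting cycle attracts a critical point. So if $|\Lambda|=0$, then (i) holds.

Suppose that $|\Lambda|>0$, and let $E\subset\Lambda$ be any forward invariant set of positive measure. Take a density point $x$ of $E$ with the above properties. Passing to a limit along good times, we find that $E$ has full measure in a ball $B=B(y,r)$. In particular $B\subset\Lambda$. Choose good times $k<k'$ with $f_a^k(x)$ and $f_a^{k'}(x)$ very close to $y$, and with $k'$ much larger than $k$. The pullback of $B'=B(y,r/2)$ from time $k'$ to time $k$ lies in the interior of $B'$. After lifting, some map $G=F_a^{k'-k}-m$ therefore moves both endpoints of $B'$ outwards. They are free, so their $G$-orbits are unbounded. Thus an iterate of $B'$ covers the circle, and $E$ has full measure.

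Taking $E=\Lambda$ shows that there is no attracting cycle, so all critical points are Collet--Eckmann. Next choose a set $E_0$ of positive measure on which $r$ and the lower bound for the density of good times are uniform. Let $E_k\subset E_0$ consist of the points for which $k$ is good. Distinct pullbacks of a ball under $f_a^k$ are disjoint, so $(f_a^k)_*(\mathrm{Leb}|E_k)$ has density at most $C/r$. Hence any limit point $\mu$ of $\frac1n\sum_{k<n}(f_a^k)_*\mathrm{Leb}$ has a nonzero absolutely continuous part $\mu_{ac}$.

The measure $(f_a)_*\mu_{ac}$ is absolutely continuous, is at most $\mu$, and has the same mass as $\mu_{ac}$. So $\mu_{ac}$ is invariant. Since every forward invariant set of positive Lebesgue measure has full measure, the normalization of $\mu_{ac}$ is ergodic and its basin has full measure. This proves (ii).
\end{proof}

\end{document}
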